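# The exact range of the Calderón–Zygmund theory for double phase equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Filippis and Mingione proved Calderón–Zygmund estimates for double phase equations when $q/p\le 1+\alpha/n$. Under the same structural hypotheses, we determine all $(n,p,q,\alpha,\gamma)$ for which the Calderón–Zygmund implication holds in $L^\gamma$, including all endpoints. The range is strictly larger than the known one, and nothing beyond finite energy is assumed about the solution. We also obtain new regularity results for minimizers, and show that in high dimensions minimizers can be unbounded although $q\le p+\alpha$.

## 1. Introduction

Let $n\ge2$, $1<p<q$ and $0<\alpha\le1$. Let $\Omega\subset\mathbb R^n$ be bounded and open, and let $0\le a\in C^{0,\alpha}(\Omega)$. For a scalar or vector $z$ put
$$H(x,z)=|z|^p+a(x)|z|^q,\qquad h(x,z)=|z|^{p-1}+a(x)|z|^{q-1}.$$
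We study the scalar equation
$$\operatorname{div}A(x,Du)=\operatorname{div}G(x,F)\quad\text{in }\Omega\tag{1.1}$$
under the hypotheses of [DM]. Thus $A$ is continuous and is $C^1$ in $z\ne0$, $G$ is Carathéodory, and
$$\begin{gathered}
|A(x,z)|+|\partial_zA(x,z)||z|\le Lh(x,z),\qquad |G(x,z)|\le Lh(x,z),\\
\partial_zA(x,z)\xi\cdot\xi\ge\nu\big(|z|^{p-2}+a(x)|z|^{q-2}\big)|\xi|^2,\\
|A(x_1,z)-A(x_2,z)|\le L|a(x_1)-a(x_2)||z|^{q-1}.
\end{gathered}\tag{1.2}$$
A *solution* is a distributional solution $u\in W^{1,1}(\Omega)$ with $H(\cdot,Du),H(\cdot,F)\in L^1(\Omega)$. The *model equation* is the case $A=G=|z|^{p-2}z+a(x)|z|^{q-2}z$.

For $\gamma>1$, we say that $\mathrm{CZ}(\gamma)$ holds for $(n,p,q,\alpha)$ if every solution of every such equation satisfies
$$H(\cdot,F)\in L^\gamma_{\rm loc}(\Omega)\ \Longrightarrow\ H(\cdot,Du)\in L^\gamma_{\rm loc}(\Omega).$$

### Known results

Colombo and Mingione [CM2] proved $\mathrm{CZ}(\gamma)$ for all $\gamma>1$ when $q/p<1+\alpha/n$. De Filippis and Mingione [DM] reached
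$$q/p\le1+\alpha/n.\tag{1.3}$$
Later work treats more general operators [BBO, BCR, BK, OP]. To my knowledge, (1.3) has remained the best range for (1.1), for each $\gamma$, unless more is assumed about $u$. For example, a variant in [CM2] allows $q\le p+\alpha$ for minimizers that are assumed bounded, under a Morrey condition on $F$.

More is known for local minimizers of $\mathcal P(u)=\int H(x,Du)\,dx$, which correspond to $F=0$. Their gradient is locally Hölder continuous in each of these cases:

- (1.3) holds [BCM].
- $q\le p+\alpha$ and $u$ is assumed bounded [CM1, BCM].
- $n<p<q<p+\alpha\frac{p-1}{n-1}$. This recent result of Hästö and Ok [HO] excludes the endpoint.

Smooth functions are dense in the energy space if $q\le p+\alpha\max\{1,\frac{p-1}{n-1}\}$ [BGS, HO]. Above this threshold density can fail and minimizers can be irregular [BDS1, BDS2]. The earlier counterexample in [ELM] needs $p<n<n+\alpha<q$.

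### New results

**Theorem 1.** *Let $\gamma>1$. Then $\mathrm{CZ}(\gamma)$ holds if and only if all three of the following conditions hold:*
$$q\le p+\frac{\alpha\gamma p}{n},\tag{C1}$$
$$q\le p+\alpha\max\Big\{1,\frac{p-1}{n-1}\Big\},\tag{C2}$$
$$q\,(n-1-p)\le p\,(n-1+\alpha).\tag{C3}$$
*If one of them fails, there is a counterexample for the model equation.*

Sufficiency follows from a stronger statement. Write $(g)_B$ for the mean of $g$ over $B$, and set
$$\beta=\frac{\alpha}{q-p}.$$

**Theorem 2.** *Assume (C2) and (C3). Let $u$ be a solution and let $\Omega_0\Subset\Omega$ be open. Suppose that*
$$r^{\beta p}\,(H(\cdot,F))_{B_r(x)}\le\omega(r)\qquad\text{for }x\in\Omega_0,\quad 0<r\le\tfrac12\operatorname{dist}(\Omega_0,\partial\Omega),\tag{1.4}$$
*where $\omega$ is nondecreasing and $\omega(0+)=0$. Then for every $\gamma>1$ there is $r_0>0$ such that*
$$\big(H(\cdot,Du)^\gamma\big)_{B_{\varrho/2}}^{1/\gamma}\le c\,\big(H(\cdot,Du)\big)_{B_\varrho}+c\,\big(H(\cdot,F)^\gamma\big)_{B_\varrho}^{1/\gamma}\tag{1.5}$$
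*for all balls $B_\varrho\subset\Omega_0$ with $\varrho\le r_0$. Here $c=c(n,p,q,\alpha,\nu,L,\gamma)$.*

*If (C3) is strict, then $r_0$ depends only on these parameters, $[a]_{0,\alpha}$, $\|H(\cdot,Du)\|_{L^1(\Omega)}$, $\operatorname{dist}(\Omega_0,\partial\Omega)$ and $\omega$.*

Condition (C1) says that $\beta p\ge n/\gamma$. So if (C1) holds and $H(\cdot,F)\in L^\gamma_{\rm loc}$, Hölder's inequality gives (1.4) with
$$\omega(r)=Cr^{\beta p-n/\gamma}\sup_{x\in\Omega_0}\|H(\cdot,F)\|_{L^\gamma(B_r(x))},$$
which tends to $0$ with $r$. Hence Theorem 2 implies the sufficiency part of Theorem 1.

Under (1.3), condition (C2) holds and both (C1) and (C3) are strict. We therefore recover the main theorem of [DM], now with $c$ independent of $u$, $F$ and $a$.

**Corollary 3.** *If (C2) and (C3) hold, every local minimizer of $\mathcal P$ has a locally Hölder continuous gradient. If (C3) fails, then for some $a$ there is a local minimizer that is not locally bounded.*

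These results go beyond the previous ones as follows.

- For every $\gamma>1$ and every $p\ne n$, the range of $q$ is strictly larger than (1.3), and it is optimal.
- Letting $\gamma\downarrow1$ shows that $\mathrm{CZ}(\gamma)$ holds for all $\gamma>1$ simultaneously exactly when (1.3) holds.
- Corollary 3 includes the endpoint left out in [HO]. It also removes the boundedness assumption of [CM1] in precisely the cases where it can be removed.

For example, take $p=2$, $q=3$ and $\alpha=1$. Then (1.3) covers only $n=2$. Theorem 1 shows that $\mathrm{CZ}(\gamma)$ holds if and only if $n\le9$ and $\gamma\ge n/2$.

### Method

Beyond (1.3), finite energy does not control the scale-invariant quantity $r^{\beta p}(H(\cdot,Du))_{B_r}$. The main step, in Section 3, uses the equation to make this quantity small at some scale around every point where $a$ is small. Section 4 proves a comparison estimate that needs only this smallness. Section 5 completes the positive results, and Section 6 contains the counterexamples.

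Several ideas are borrowed:

- Cut-off functions adapted to good spheres come from Bella–Schäffner [BS] and Hirsch–Schäffner [HS].
- Section 3 uses De Giorgi's level-set method in the spirit of Kilpeläinen–Malý [KM], and a weighted form of Moser's logarithmic estimate.
- The exit-time argument is that of Acerbi–Mingione [AM], as used in [CM2].
- Singularities along thin tubes are suggested by the examples in [M, FSS].

## 2. Preliminaries

Besides textbook facts, we use four quoted results.

**(Q1)** [L]. If $x_1$ is fixed and $v$ is a finite-energy weak solution of $\operatorname{div}A(x_1,Dv)=0$ in a ball $B$, then
$$\sup_{\frac34B}H(x_1,Dv)\le C(n,p,q,\nu,L)\,(H(x_1,Dv))_B.$$

**(Q2)** [AF, DMS]. Let $w\in W^{1,p}_0(B_1)$, extended by zero, and let $\Lambda>0$. There is a Lipschitz function $w_\Lambda$ vanishing outside $B_1$ such that $|Dw_\Lambda|\le C(n)\Lambda$ and $Dw_\Lambda=Dw$ a.e. on $\{\mathcal M(|Dw|)\le\Lambda\}$. Here $\mathcal M$ is the maximal operator.

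**(Q3)** [BDS1, Theorem 34]. Let $Q=(-1,1)^n$. If (C2) fails, there is $0\le a\in C^{0,\alpha}(\overline Q)$ such that smooth functions are not dense in $W^{1,H}(Q)$. This is the reflexive space with norm $\|v\|_{W^{1,p}}+\|a^{1/q}Dv\|_{L^q}$.

**(Q4)** [BCM, Theorem 1.3]. If a local minimizer of $\mathcal P$ belongs to $C^{0,\theta}_{\rm loc}$ with $0<\theta<1$ and $q<p+\alpha/(1-\theta)$, then its gradient is locally Hölder continuous.

In Sections 2–5 we assume (C2) and (C3), and we write
$$U=H(\cdot,Du),\qquad f=H(\cdot,F),\qquad J=A(\cdot,Du)-G(\cdot,F).$$
Unless stated otherwise, constants depend only on $n,p,q,\alpha,\nu,L$. The substitution $(u,F,a)\mapsto(u/\mu,F/\mu,\mu^{q-p}a)$, with the corresponding change of $A$ and $G$, preserves (1.2). So we assume $[a]_{0,\alpha}\le1$. Note also that $-u$ solves an equation of the same type.

For $s,t\ge0$ and $0<\tau\le1$ we have Young's inequalities
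$$\begin{aligned}h(x,s)t&\le\tau H(x,s)+\tau^{1-q}H(x,t),\\ h(x,s)t&\le\tau H(x,t)+\tau^{-1/(p-1)}H(x,s).\end{aligned}\tag{2.1}$$
With $s=|z_1|+|z_2|$, (1.2) gives the usual monotonicity estimate
$$(A(x,z_1)-A(x,z_2))\cdot(z_1-z_2)\ge c\,(s^{p-2}+a(x)s^{q-2})|z_1-z_2|^2.\tag{2.2}$$
In particular $A(x,z)\cdot z\ge cH(x,z)$. Together with (2.1), this yields
$$J\cdot(Du-\xi)\ge cU-Cf-CH(x,\xi)\qquad\text{for all }\xi\in\mathbb R^n.\tag{2.3}$$

### Test functions

The next lemma is known; see [CM1, BGS], and [HO] for $p>n$. We include a short proof. The idea of flattening the range of $\varphi$ appears in [HO].

**Lemma 2.1.** *Let $\varphi\in W^{1,1}(\Omega)$ with $H(\cdot,D\varphi)\in L^1(\Omega)$, and let $\varphi_\varepsilon$ be its mollifications.*

1. *If $\Omega'\Subset\Omega$ and $\|D\varphi_\varepsilon\|_{L^\infty(\Omega')}=O(\varepsilon^{-\beta})$, then $\int_{\Omega'}H(x,D\varphi_\varepsilon-D\varphi)\to0$. This part does not use (C2) or (C3).*
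2. *If $\varphi$ has compact support, then $\int J\cdot D\varphi=0$.*

*Proof.* (1) We have $a(x)\le\inf_{B_\varepsilon(x)}a+[a]_{0,\alpha}\varepsilon^\alpha$ and $\varepsilon^\alpha|D\varphi_\varepsilon|^{q-p}=O(1)$. By Jensen's inequality, $H(x,D\varphi_\varepsilon)$ is bounded on $\Omega'$ by a fixed multiple of the mollification of $H(\cdot,D\varphi)$. Vitali's convergence theorem gives the claim.

(2) By (2.1), the identity passes to limits with $\int H(x,D\varphi_k-D\varphi)\to0$. If $p\le n$, then $\beta\ge1$, so part (1) applies to bounded $\varphi$. The general case follows by truncation.

Let $p>n$, so that $\beta\ge\frac{n-1}{p-1}$. Then part (1) applies to functions in $C^{0,(p-n)/(p-1)}$. Extend $\varphi$ by zero and put $m(I)=\int_{\{\varphi\in I\}}|D\varphi|^p$. Let $E_k$ be the union of all open intervals $I$ with $m(I)>k|I|$. These sets decrease, and $|E_k|\le2m(\mathbb R)/k$. Set
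$$\psi_k(t)=\int_0^t\mathbf 1_{\mathbb R\setminus E_k}(s)\,ds.$$

For a ball $B_r$ let $I=(\inf_{B_r}\varphi,\sup_{B_r}\varphi)$. If $I\subset E_k$, then $\psi_k\circ\varphi$ is constant on $B_r$. Otherwise Morrey's inequality gives
$$|I|^p\le Cr^{p-n}m(I)\le Ckr^{p-n}|I|.$$
Thus $\psi_k\circ\varphi\in C^{0,(p-n)/(p-1)}$, and it has compact support in $\Omega$. Its gradient is $\mathbf 1_{\{\varphi\notin E_k\}}D\varphi$. This tends to $D\varphi$ a.e., because $D\varphi=0$ a.e. on the preimage of a null set. Dominated convergence finishes the proof. ∎

Let $v=(u-k)_+$ or $v=u-k$. Let $\eta$ be Lipschitz with compact support in $\Omega$, with $0\le\eta\le1$. Testing with $\eta^qv$ and using (2.3) with $\xi=-qvD\eta/\eta$ gives
$$\int\eta^qH(x,Dv)\le C\int H(x,vD\eta)+C\int\eta^qf.\tag{2.4}$$
The test function is admissible whenever the right-hand side is finite.

### A cut-off lemma

Condition (C3) enters the positive results only through the following lemma.

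**Lemma 2.2.** *There is $\kappa=\kappa(n,p,q,\alpha)\ge0$, positive if (C3) is strict, with the following property. Let $0\le b\le1$ and $[b]_{0,\alpha}\le1$ on $B_1$. Let $v\in W^{1,p}(B_1)$ with $b|Dv|^q\in L^1(B_{3/4})$. Then there is a Lipschitz function $\eta$ with $\mathbf 1_{B_{1/2}}\le\eta\le\mathbf 1_{B_{3/4}}$ and $|D\eta|\le16$ such that, for all $\ell\in(0,1]$,*
$$\int b|v|^q|D\eta|^q\le C\ell^q\int_{B_{3/4}}b|Dv|^q+C\ell^{-\alpha}|\{v\ne0\}|^\kappa\|v\|_{W^{1,p}(B_1)}^q.$$

*Proof.* Put $N=n-1$ and $m=\max\{1,\frac{qN}{N+\alpha}\}\le q$. Let $\mathcal T$ be the set of $t\in(\frac12,\frac34)$ such that:

- $v|_{\partial B_t}\in W^{1,p}(\partial B_t)$, with tangential gradient bounded by $|Dv|$;
- $\int_{\partial B_t}g\le16\int_{B_{3/4}}g$ for each of $g=b|Dv|^q$, $g=|v|^p+|Dv|^p$ and $g=\mathbf 1_{\{v\ne0\}}$.

By Chebyshev's inequality, $|\mathcal T|\ge\frac1{16}$. Define $\eta(x)=|\mathcal T\cap(|x|,1)|/|\mathcal T|$.

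Fix $t\in\mathcal T$ and let $S=\partial B_t$. For $x\in S$ with $b(x)>0$ put
$$\rho=\ell\,(b(x)/2)^{1/\alpha}\le\tfrac12,\qquad S_x=S\cap B_\rho(x).$$
On $S_x$ we have $b(x)/2\le b\le3b(x)/2$. The Poincaré and Hölder inequalities give
$$\int_{S_x}b|v|^q\le C\rho^q\int_{S_x}b|Dv|^q+Cb(x)\rho^{N-Nq/m}\|v\|_{L^m(S_x)}^q.$$
Since $N-Nq/m\ge-\alpha$, we have $b(x)\rho^{N-Nq/m}\le2\ell^{-\alpha}$. Sum over a Besicovitch subcover of $S\cap\{b>0\}$ and use $q\ge m$:
$$\int_Sb|v|^q\le C\ell^q\int_Sb|Dv|^q+C\ell^{-\alpha}\|v\|_{L^m(S)}^q.$$

If $p<N$, condition (C3) says that $m\le Np/(N-p)$. So in all cases $W^{1,p}(S)\subset L^{m_1}(S)$ for some finite $m_1\ge m$, and we can take $m_1>m$ if (C3) is strict. With $\kappa=q(1/m-1/m_1)$,
$$\|v\|_{L^m(S)}^q\le C\,\mathcal H^N(S\cap\{v\ne0\})^\kappa\|v\|_{W^{1,p}(S)}^q.$$
Use the definition of $\mathcal T$ and integrate over $t\in\mathcal T$. ∎

## 3. Existence of a scale with small energy

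Assume the hypotheses of Theorem 2, and set
$$\Psi(x,r)=r^{\beta p}(U)_{B_r(x)}.$$

**Proposition 3.1.** *Let $\varepsilon>0$ and $0<R_0\le\frac14\min\{1,\operatorname{dist}(\Omega_0,\partial\Omega)\}$. There is $r_*\in(0,R_0)$ such that every $x_0\in\Omega_0$ with $a(x_0)\le r_*^\alpha$ satisfies*
$$\Psi(x_0,r)\le\varepsilon\quad\text{for some }r\in[r_*,R_0].$$
*If (C3) is strict, $r_*$ depends only on $n,p,q,\alpha,\nu,L,\varepsilon,R_0,\omega$ and $\|U\|_{L^1(\Omega)}$.*

In the proof all balls are centred at $x_0$.

### 3.1. Proof for $\beta\ge1$

We will start from a radius $R$ and halve it a bounded number of times. Both $R$ and this bound will be independent of $x_0$, and they determine $r_*$. We may therefore assume $a(x_0)\le r^\alpha$ for every radius $r$ used below. Put
$$Y(k,r)=r^{\beta p}\Big(H(\cdot,D(u-k)_+)+r^{-p}(u-k)_+^p\Big)_{B_r},\qquad \sigma(k,r)=\frac{|B_r\cap\{u>k\}|}{|B_r|}.$$
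Both are nonincreasing in $k$. For $d>0$, Chebyshev's inequality gives
$$\sigma(k+dr^{1-\beta},r)\le d^{-p}Y(k,r).\tag{3.1}$$

**Step 1: three inequalities.** Rescale to $B_1$, replacing $u$, $F$, $a$ by
$$r^{\beta-1}u(x_0+ry),\qquad r^\beta F(x_0+ry),\qquad r^{-\alpha}a(x_0+ry),$$
and $k$ by $r^{\beta-1}k$. The new coefficient satisfies $a\le2$ and $[a]_{0,\alpha}\le1$.

Apply (2.4) to $v=(u-k)_+$, with the cut-off given by Lemma 2.2 for $b=a/2$. By the Hölder and Sobolev inequalities, $\int_{B_1}v^p\le C|\{v>0\}|^{1/n}\|v\|_{W^{1,p}}^p$. In the original variables, with $Y=Y(k,r)$ and $\sigma=\sigma(k,r)$, we obtain
$$Y(k,r/2)\le C_1\big[\sigma^{1/n}+\ell^q+\ell^{-\alpha}\sigma^\kappa Y^{q/p-1}\big]Y+C_1\omega(r)\qquad(0<\ell\le1).\tag{3.2}$$

In the rescaled variables, apply (2.4) with the same cut-off to $(u-k+s)_+\le v+s$, and take $\ell=1$. This gives
$$Y(k-sr^{1-\beta},r/2)\le C\big(Y(k,r)+s^p+\omega(r)\big)\qquad\text{if }Y(k,r)\le1,\ 0\le s\le1.\tag{3.3}$$

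Choose $\ell$, and then $c_0\in(0,1)$, so that
$$C_1\big[c_0^{1/n}+\ell^q+\ell^{-\alpha}c_0^{q/p-1}\big]\le\tfrac12,\qquad C_1c_0\le\tfrac12.$$
Let $d\in(0,1]$; it will be chosen in terms of $\varepsilon$. Fix $R\le R_0$ with $\omega(R)\le c_0^2d^p$, so that $C_1\omega(r)\le c_0d^p/2$ for $r\le R$. For such $r$, (3.1) and (3.2) give
$$Y(k,r)\le c_0d^p\ \Longrightarrow\ Y(k+dr^{1-\beta},r/2)\le c_0d^p.\tag{3.4}$$

**Step 2: trapping $u$ in an interval.** Define $Y^-$ like $Y$, with $(k-u)_+$ in place of $(u-k)_+$. Say that $P(r,T)$ holds if there are $k^-\le k^+$ with
$$k^+-k^-=Tr^{1-\beta},\qquad Y(k^+,r)\le c_0d^p,\qquad Y^-(k^-,r)\le c_0d^p.$$

Then $P(R/2,T_0)$ holds for some $T_0$ independent of $x_0$. Indeed, if $\Omega_1$ is the $R_0$-neighbourhood of $\Omega_0$, then $\int_{\Omega_1\cap\{|u|>k\}}(U+|u|^p)\to0$ as $k\to\infty$.

If (C3) is strict, $T_0$ can be chosen quantitatively. With $k_0=(u)_{B_R}$, Poincaré's inequality gives $Y(k_0,R)\le E:=CR^{\beta p-n}\|U\|_{L^1}$. By (3.1), $\sigma(k_0+tR^{1-\beta},R)\le Et^{-p}$. Since $\kappa>0$, choosing $\ell$ small and then $t$ large in (3.2) gives $Y(k_0+tR^{1-\beta},R/2)\le c_0d^p$. The same applies to $-u$.

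Next, $U=H(\cdot,D(u-k^-)_+)+H(\cdot,D(k^--u)_+)$. Hence (3.3) with $k=k^+$ and $s=T$ shows that, for $r\le R$,
$$P(r,T)\text{ and }T\le1\ \Longrightarrow\ \Psi(x_0,r/2)\le C(T^p+d^p).\tag{3.5}$$
It remains to make $T$ small.

**Step 3: the case $\beta>1$.** Applying (3.4) to $u$ and $-u$ gives
$$P(r,T)\ \Longrightarrow\ P\big(r/2,\,2^{1-\beta}(T+2d)\big).$$
After a number of steps depending only on $T_0,d,\beta$, we reach $T\le C(\beta)d$. If $d$ was chosen small enough in terms of $\varepsilon$, (3.5) finishes the proof.

**Step 4: the case $\beta=1$.** Fix $T_*\in(0,1]$ with $2CT_*^p\le\varepsilon$, where $C$ is the constant in (3.5). Put $s_i=2^{-i}T_*$ and $d=s_{M+1}/4$. The integer $M$ will depend only on the structural constants. We claim that
$$P(r,T)\text{ and }T\ge T_*\ \Longrightarrow\ P(r/4,\,T-2d).\tag{3.6}$$

One of the sets $\{u\le k^+-s_1\}$ and $\{u\ge k^-+s_1\}$ fills at least half of $B_{r/2}$. By symmetry, suppose it is the first. By (3.3),
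$$Y(k^+-s_i,r/2)\le Cs_i^p\qquad(1\le i\le M+1).$$
Let $\sigma_i=\sigma(k^+-s_i,r/2)$. The function $\min\{(u-k^++s_i)_+,s_{i+1}\}$ vanishes on half of $B_{r/2}$. The $L^1$ Poincaré inequality and Hölder's inequality therefore give
$$s_{i+1}\sigma_{i+1}\le Cs_i(\sigma_i-\sigma_{i+1})^{1/p'},\qquad p'=\frac p{p-1}.$$
Divide by $s_{i+1}$, raise to the power $p'$ and sum over $1\le i\le M$. This yields $\sigma_{M+1}\le CM^{-1/p'}$. Now (3.2) at radius $r/2$ gives
$$Y(k^+-4d,r/4)\le C\big[M^{-1/(np')}+\ell^q+\ell^{-\alpha}2^{-M(q-p)}\big]d^p+\tfrac12c_0d^p.$$
This is at most $c_0d^p$ if we choose $\ell$ small and then $M$ large. Two applications of (3.4) to $-u$ give $Y^-(k^--2d,r/4)\le c_0d^p$. This proves (3.6).

After at most $T_0/(2d)$ applications of (3.6) we have $T<T_*$, and (3.5) finishes the proof. ∎

### 3.2. Proof for $\beta<1$

Now (C2) forces $p>n$ and $\beta(p-1)\ge n-1$. In particular $u$ is continuous. Assume $x_0=0$ and $u(0)=0$, and put
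$$\theta=1-\beta,\qquad \chi=n-\theta-\beta p=n-1-\beta(p-1)\le0.$$
Let $\delta\in(0,1)$ be small, and fix $R\le R_0$ with $\omega(2R)\le\delta^p$. For an integer $M$ to be chosen, set
$$r_j=2^{-j}R,\qquad r_*=r_M,\qquad \rho(x)=\max\{|x|,r_*\},\qquad w=u\rho^{-\theta}.$$
The hypothesis $a(0)\le r_*^\alpha$ gives $a\le2\rho^\alpha$. Below, constants $C$ do not depend on $\delta$, $R$ or $M$.

**Step 1: a weighted logarithmic estimate.** Define $\psi$ by $\psi(0)=0$ and $\psi'(t)=(\delta+|t|)^{-p}\mathbf 1_{\{|t|<1\}}$. Take a cut-off with $\mathbf 1_{B_R}\le\eta\le\mathbf 1_{B_{2R}}$ and $|D\eta|\le1/R$. We test with $\eta\psi(w)$, which is admissible because $u$ is locally bounded.

We have $Dw=\rho^{-\theta}(Du-\xi)$, where $\xi=\theta uD\rho/\rho$ satisfies $|\xi|\le|w|\rho^{-\beta}$. Since $a\le2\rho^\alpha$ and $\beta(q-p)=\alpha$,
$$\psi'(w)H(x,\xi)\le3\rho^{-\beta p}.\tag{3.7}$$
Thus (2.3) gives
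$$\int_{B_R}\psi'(w)\rho^{-\theta}|Du|^p\le C\int_{B_{2R}}\big(\rho^{-\theta-\beta p}+\delta^{-p}\rho^{-\theta}f\big)+\frac{C}{\delta^pR}\int_{B_{2R}}|J|.\tag{3.8}$$
On $B_{2R}$ we have $|J|\le C(1+U+f)$. So the last term is bounded by a number $\Gamma$ depending only on $\delta$, $R$, $\|U\|_{L^1}$ and the structural constants. Fix $M\ge\max\{1,\Gamma\}$.

Let $\mathcal A_j=B_{r_j}\setminus\overline{B_{r_{j+1}}}$ and $\Sigma=\sum_{j=0}^{M-1}r_j^\chi$. Since $\chi\le0$, we have $\Sigma\ge M\ge\Gamma$. Split $B_{2R}$ into $B_{2R}\setminus B_R$, the annuli $\mathcal A_j$ and $B_{r_M}$. By (1.4), the right-hand side of (3.8) is at most $C\Sigma$.

Set $W=\log(\delta+\min\{|w|,1\})$. By (3.7),
$$|DW|^p=\psi'(w)|Dw|^p\le C\rho^{-\theta p}\big(\psi'(w)|Du|^p+\rho^{-\beta p}\big).$$
Multiply by $\rho^{\theta p-\theta}=\rho^{\chi+p-n}$ and integrate:
$$\sum_{j=0}^{M-1}r_j^\chi\Big(r_j^{p-n}\int_{\mathcal A_j}|DW|^p\Big)\le C\Sigma.$$
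For some $j<M$ the term in parentheses is therefore at most $C$. Morrey's inequality on the annulus gives
$$\operatorname{osc}_{\overline{\mathcal A_j}}W\le C.\tag{3.9}$$

**Step 2: an approximate maximum principle.** Let $r=r_j$. Test the equation with $\varphi=(u-\max_{\partial B_r}u)_+\mathbf 1_{B_r}$. By (2.3) and (1.4),
$$\int|D\varphi|^p\le C\int_{B_r}f\le C\delta^pr^{n-\beta p}.$$
Morrey's inequality gives $\varphi(0)\le C\delta r^\theta$. Since $u(0)=0$, it follows that $\max_{\partial B_r}w\ge-C\delta$. In the same way, $\min_{\partial B_r}w\le C\delta$. The sphere is connected, so $|w|\le C\delta$ at some point of $\partial B_r$.

By (3.9), $\min\{|w|,1\}\le C\delta$ on all of $\mathcal A_j$. For small $\delta$ this means $|u|\le C\delta r^\theta$ on $\mathcal A_j$. Apply (2.4) with $v=u$ and a standard cut-off between $B_{r/2}$ and $B_r$. Using $a\le2r^\alpha$ on $B_r$, we obtain
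$$\Psi(x_0,r/2)\le C\delta^p.$$
Here $r/2\ge r_*$, and $C\delta^p\le\varepsilon$ for small $\delta$. ∎

## 4. A comparison estimate

**Proposition 4.1.** *There is $K=K(n,p,q,\nu,L)\ge1$ such that for every $\delta>0$ there is $\varepsilon=\varepsilon(\delta,n,p,q,\alpha,\nu,L)\in(0,1)$ with the following property. Let $B=B_r(x_0)\Subset\Omega$ and $\lambda>0$ satisfy*
$$(U)_B\le\lambda,\qquad(f)_B\le\varepsilon\lambda,$$
*and suppose that*
$$r^{\beta p}\lambda\le\varepsilon\qquad\text{or}\qquad r^\alpha\le\varepsilon a(x_0).\tag{4.1}$$
*Then*
$$\int_{\frac12B\cap\{U>K\lambda\}}U\le\delta\lambda|B|.$$

*Proof.* Consider any sequence of equations, solutions, balls and levels that satisfy the hypotheses with $\varepsilon\to0$. It suffices to show that the last integral, divided by $\lambda|B|$, tends to $0$. We omit the index of the sequence.

**Step 1: normalization.** Let $x_1$ minimize $a$ on $\overline B$, and define $\mu>0$ by $H(x_1,\mu)=\lambda$. Replace $u$, $F$, $A$ by
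$$\frac{u(x_0+ry)}{r\mu},\qquad\frac{F(x_0+ry)}\mu,\qquad\frac\mu\lambda A(x_0+ry,\mu z),$$
and treat $G$ like $A$. The energy density on $B_1$ becomes
$$H(y,z)=H_0(z)+b(y)|z|^q,\qquad H_0(z)=a_1|z|^p+a_0|z|^q.$$
Here $a_1=\mu^p/\lambda$, $a_0=1-a_1\ge0$, and $b(y)=\mu^q\lambda^{-1}(a(x_0+ry)-a(x_1))\ge0$. The inequalities (1.2), (2.1) and (2.2) persist, with the factor $a_1$ in front of the $p$-terms. Moreover $(U)_{B_1}\le1$ and $(f)_{B_1}\to0$.

We have $[b]_{0,\alpha}\le r^\alpha\mu^q/\lambda$. In the first case of (4.1), this is at most $r^\alpha\lambda^{(q-p)/p}\le\varepsilon^{(q-p)/p}$. In the second, it is at most $r^\alpha/a(x_1)\le\varepsilon/(1-\varepsilon)$. Since $\min b=0$, there are numbers $\vartheta\to0$, which we may take in $(0,1]$, with
$$0\le b\le\vartheta,\qquad[b]_{0,\alpha}\le\vartheta.$$

Let $A_0$ be the rescaled field frozen at $x_1$. By the theory of monotone operators, there is $v\in u+W_0^{1,H_0}(B_1)$ with $\operatorname{div}A_0(Dv)=0$. Testing with $w=u-v$ gives $\int H_0(Dv)\le C\int H_0(Du)\le C$.

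Since $H_0(z)\ge|z|^p$ for $|z|\ge1$, both $Du$ and $Dv$ are bounded in $L^p(B_1)$. By (Q1),
$$|Dv|\le K_1=K_1(n,p,q,\nu,L)\quad\text{on }B_{3/4}.\tag{4.2}$$

**Step 2: $Dw\to0$ in $L^1(B_1)$.** Let
$$\mathcal D=(A_0(Du)-A_0(Dv))\cdot Dw\ge0,\qquad E_\Lambda=B_1\cap\{\mathcal M(|Dw|)>\Lambda\}.$$
Test both equations with the function $w_\Lambda$ from (Q2):
$$\Big|\int_{B_1}(A_0(Du)-A_0(Dv))\cdot Dw_\Lambda\Big|\le C\Lambda\int_{B_1}\big(b|Du|^{q-1}+h(y,F)\big)=\Lambda\,o(1).$$
Here we used $\int b|Du|^{q-1}\le C\vartheta^{1/q}(\int U)^{1-1/q}$, and the second inequality in (2.1) with $t=1$. Consequently
$$\int_{B_1\setminus E_\Lambda}\mathcal D\le C\Lambda\int_{E_\Lambda}\big(|A_0(Du)|+|A_0(Dv)|\big)+\Lambda\,o(1).$$

Fix $M$ and sum over $\Lambda=2^i$ for $M<i\le2M$. We have $\sum_i2^i\mathbf 1_{E_{2^i}}\le2\mathcal M(|Dw|)$. The maximal theorem in $L^p$ and $L^q$ gives $\int H_0(\mathcal M(|Dw|))\le C$. So (2.1) yields
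$$M\int_{B_1\setminus E_{2^M}}\mathcal D\le C+4^Mo(1).$$
Also $|E_{2^M}|\le C2^{-M}$. As $M$ is arbitrary, $\mathcal D\to0$ in measure.

By (2.2) and $a_0+a_1=1$, we have $\mathcal D\ge c(s,t)>0$ wherever $|Dw|\ge s>0$ and $|Du|+|Dv|\le t$. Together with the $L^p$ bounds, this shows that $Dw\to0$ in measure, and hence in $L^1$.

**Step 3: the energy does not concentrate.** By Poincaré's inequality, $w\to0$ in $L^1$. For every $\tau>0$, Ehrling's inequality in $W^{1,p}$ and $W^{1,q}$ gives
$$\int_{B_1}H_0(w)\le\tau\int_{B_1}H_0(Dw)+C_\tau\big(\|w\|_{L^1}^p+\|w\|_{L^1}^q\big).$$
Therefore $\int_{B_1}H_0(w)\to0$.

By (4.2), $\int_{B_{3/4}}H(y,Dw)\le C$. Lemma 2.2, applied to $w$ and $b/\vartheta$, gives a cut-off $\eta$ with
$$\int b|w|^q|D\eta|^q\le C\ell^q+C\vartheta\ell^{-\alpha}\qquad\text{for all }\ell\in(0,1].$$
Hence $\int H(y,wD\eta)\to0$. We may test with $\eta w$ by Lemma 2.1, and (2.1) gives
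$$\int\eta A(y,Du)\cdot Dw=\int\eta G(y,F)\cdot Dw-\int wJ\cdot D\eta\longrightarrow0.\tag{4.3}$$

By (4.2) and coercivity, there is $K_2=K_2(n,p,q,\nu,L)\ge1$ such that on $B_{3/4}\cap\{|Du|>K_2\}$,
$$A(y,Du)\cdot Dw\ge(c-LK_1/K_2)U\ge\tfrac c2U.$$
The set $\{|Du|\le K_2\}$ contributes at most $C\|Dw\|_{L^1}\to0$ in absolute value to the left-hand side of (4.3). Thus $\int_{B_{1/2}\cap\{|Du|>K_2\}}U\to0$. Finally, $U>K:=2K_2^q$ implies $|Du|>K_2$. ∎

## 5. Proof of Theorem 2

**Lemma 5.1.** *For every $\varepsilon'\in(0,1)$ there is $r_0>0$ such that, for all $x\in\Omega_0$ and $r\le r_0$,*
$$\Psi(x,r)\le\varepsilon'\qquad\text{or}\qquad r^\alpha\le\varepsilon'a(x).$$

*Proof.* Choose $\tau\in(0,\frac12]$ with $(K+1)\tau^{\beta p}\le1$. Let $\varepsilon_1$ be given by Proposition 4.1 for $\delta=\tau^n$. Put $\varepsilon_2=\min\{\varepsilon_1,\tau^n\varepsilon'\}$, and choose $R_0$ as in Proposition 3.1 with $\omega(R_0)\le\varepsilon_1\varepsilon_2$.

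Suppose that $r\le R_0$ and $\Psi(x,r)\le\varepsilon_2$. Proposition 4.1 with $\lambda=\varepsilon_2r^{-\beta p}$ gives $(U)_{B_{\tau r}(x)}\le(K+1)\lambda$. Hence $\Psi(x,\tau r)\le\varepsilon_2$. By iteration, $\Psi(x,s)\le\tau^{-n}\varepsilon_2\le\varepsilon'$ for all $s\le r$.

Let $r_*$ be given by Proposition 3.1 for $\varepsilon_2$ and $R_0$, and put $r_0=(\varepsilon')^{1/\alpha}r_*$. If $a(x)\le r_*^\alpha$, the first alternative holds for all $r\le r_*$. Otherwise the second holds for all $r\le r_0$. ∎

*Proof of Theorem 2.* Fix $\delta$ by $2\cdot10^n\delta(4K)^{\gamma-1}=\frac12$, and take the corresponding $\varepsilon$ from Proposition 4.1. Apply Lemma 5.1 with $\varepsilon'=10^{-n}\varepsilon/2$, and decrease $r_0$ so that $\omega(r_0)\le\varepsilon\varepsilon'$. This $r_0$ has the stated dependence.

Let $B_\varrho\subset\Omega_0$ with $\varrho\le r_0$. We may assume $f\in L^\gamma(B_\varrho)$. For $\varrho/2\le s<t\le\varrho$ put
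$$g=f/\varepsilon,\qquad\lambda_0=(U+g)_{B_\varrho},\qquad\lambda_1=\Big(\frac{10\varrho}{t-s}\Big)^n\lambda_0.$$

Let $\lambda>\lambda_1$. For $x\in B_s$ and $\frac{t-s}{10}\le r\le t-s$, we have $(U+g)_{B_r(x)}<\lambda$. So for a.e. $x\in B_s\cap\{U>\lambda\}$ there is a largest $r<\frac{t-s}{10}$ at which this mean equals $\lambda$. Vitali's lemma gives disjoint balls $B^i=B_{r_i}(x_i)$ such that the balls $5B^i$ cover almost all of $B_s\cap\{U>\lambda\}$, and
$$10B^i\subset B_t,\qquad(U+g)_{B^i}=\lambda,\qquad(U+g)_{10B^i}\le\lambda.$$

By Lemma 5.1, either $(10r_i)^\alpha\le\varepsilon a(x_i)$, or
$$(10r_i)^{\beta p}\lambda\le10^n\big(\Psi(x_i,10r_i)+\omega(r_0)/\varepsilon\big)\le\varepsilon.$$
So Proposition 4.1 applies on $10B^i$ and gives
$$\int_{5B^i\cap\{U>K\lambda\}}U\le10^n\delta\lambda|B^i|.$$
The identity $(U+g)_{B^i}=\lambda$ implies
$$\lambda|B^i|\le2\int_{B^i\cap\{U>\lambda/4\}}U+2\int_{B^i\cap\{g>\lambda/4\}}g.$$
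Summing over $i$, we get for every $\lambda>\lambda_1$
$$\int_{B_s\cap\{U>K\lambda\}}U\le2\cdot10^n\delta\Big(\int_{B_t\cap\{U>\lambda/4\}}U+\int_{B_t\cap\{g>\lambda/4\}}g\Big).$$
For $\lambda\le\lambda_1$, the left-hand side is at most $\lambda_0|B_\varrho|$.

For $j>0$ let $I(s)=\int_{B_s}U\min\{U,j\}^{\gamma-1}$, which is finite. Multiply the preceding bounds by $(\gamma-1)K^{\gamma-1}\lambda^{\gamma-2}$ and integrate over $0<\lambda<j/K$. By Fubini's theorem and the choice of $\delta$,
$$I(s)\le\tfrac12I(t)+\tfrac12\int_{B_\varrho}g^\gamma+K^{\gamma-1}\Big(\frac{10\varrho}{t-s}\Big)^{n(\gamma-1)}\lambda_0^\gamma|B_\varrho|.$$
The standard iteration lemma [G, Lemma 6.1] gives
$$I(\varrho/2)\le c\lambda_0^\gamma|B_\varrho|+c\int_{B_\varrho}g^\gamma.$$
Letting $j\to\infty$ and using Hölder's inequality for $(g)_{B_\varrho}$ proves (1.5). ∎

*Proof of the first part of Corollary 3.* A local minimizer solves (1.1) with $A=\partial_zH$ and $F=0$. By Theorem 2, $Du\in L^s_{\rm loc}$ for every $s<\infty$. So $u\in C^{0,\theta}_{\rm loc}$ for every $\theta<1$, and (Q4) applies. ∎

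## 6. Necessity of the three conditions

In this section $A=G=|z|^{p-2}z+a(x)|z|^{q-2}z$. The map $A(x,\cdot)$ is a homeomorphism of $\mathbb R^n$. If $A(x,F)=Z$, then
$$H(x,F)=|Z||F|,\qquad|F|^{p-1}\le|Z|,\qquad a(x)|F|^{q-1}\le|Z|.\tag{6.1}$$

### 6.1. Condition (C1)

**Lemma 6.1.** *Let $\gamma>1$ and $T>0$. There are Lipschitz functions $a\ge0$ and $u$, and a bounded field $F$, all supported in $\overline{B_3}$, which satisfy the model equation in $\mathbb R^n$ and*
$$\int H(x,Du)^\gamma>T\int H(x,F)^\gamma.$$

*Proof.* Write $x=ry$ with $y\in S=\partial B_1$. Choose a smooth $g\ge1$ on $S$ such that $g^{p-1}$ has mean $2$. Since $p\gamma-1>p-1$, we can make $\int_Sg^{p\gamma-1}$ as large as we wish by concentrating $g^{p-1}-1$ near a point.

Solve $\Delta_S\phi=g^{p-1}-2$. Take $\zeta\in C_c^\infty((\frac12,2))$ equal to $1$ near $1$. The field
$$X=-\zeta(r)r^{1-n}\big(g(y)^{p-1}-2\big)y+\zeta'(r)r^{2-n}\nabla_S\phi(y)$$
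is smooth, supported in $B_2$, and divergence free. For small $d>0$ and large $M$, set
$$u=\min\{d,\ g(y)(1-r)_+\},\qquad E=\{1-d/g(y)\le r\le1\},$$
$$a(x)=M\min\{\operatorname{dist}(x,E),\ (3-|x|)_+\}.$$
Define $F$ by $A(x,F)=A(x,Du)-X$. Then the model equation holds.

On $E$ we have $a=0$ and $Du=-g(y)y+O(d)$. Hence $A(x,F)=-2y+O(d)$ there. Outside $E$ we have $Du=0$. For small $d$, independently of $M$, it follows that
$$\int H(x,Du)^\gamma\ge\frac d2\int_Sg^{p\gamma-1},\qquad\int_EH(x,F)^\gamma\le3^{p'\gamma}\mathcal H^{n-1}(S)\,d.$$

Outside $E$, $A(x,F)=-X$. By (6.1), $H(x,F)\le|X|^{p'}$ there, and $H(x,F)\to0$ pointwise as $M\to\infty$. So $\int_{\mathbb R^n\setminus E}H(x,F)^\gamma\le d$ for large $M$. Choosing first $g$, then $d$, then $M$ proves the lemma. ∎

Suppose that (C1) fails. For $k\ge1$ take $(a_k,u_k,F_k)$ from Lemma 6.1 with $T=2^k$. Let $x_k=2^{-k}e_1$ and $0<3r_k\le2^{-k-2}$. The balls $B_{3r_k}(x_k)$ are disjoint and lie in $B_{3/4}$. Define
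$$\tilde a_k(x)=\mu_k^{p-q}a_k\Big(\frac{x-x_k}{r_k}\Big),\quad\tilde u_k(x)=\mu_kr_ku_k\Big(\frac{x-x_k}{r_k}\Big),\quad\tilde F_k(x)=\mu_kF_k\Big(\frac{x-x_k}{r_k}\Big).$$
This triple again satisfies the model equation. Choose $\mu_k=C_kr_k^{-n/(p\gamma)}$, with $C_k$ independent of $r_k$, so that
$$\int\big(|D\tilde u_k|^p+\tilde a_k|D\tilde u_k|^q\big)^\gamma=1.$$
Then
$$[\tilde a_k]_{0,\alpha}=C_k'\,r_k^{\frac{n(q-p)}{p\gamma}-\alpha}.$$
The exponent is positive because (C1) fails. So we can choose $r_k$ with $[\tilde a_k]_{0,\alpha}\le2^{-k}$.

On $\Omega=B_1$ put $a=\sum\tilde a_k$, $u=\sum\tilde u_k$ and $F=\sum\tilde F_k$. Then $a\in C^{0,\alpha}$, and
$$\int H(x,Du)\le\sum_k|B_{3r_k}|^{1-1/\gamma}<\infty,\qquad\int H(x,F)^\gamma\le\sum_k2^{-k}=1.$$
The series for $u$ converges in $W^{1,p}_0(B_1)$. The field $A(x,Du)-A(x,F)$ is an $L^1$-convergent sum of divergence-free fields, so $u$ is a solution. But $\int_{B_{3/4}}H(x,Du)^\gamma=\infty$. Hence $\mathrm{CZ}(\gamma)$ fails.

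### 6.2. Condition (C2)

Suppose that (C2) fails. By Section 6.1 we may assume that (C1) holds. Take $Q$ and $a$ from (Q3), and let $V$ be the closure of the smooth functions in $W^{1,H}(Q)$. Bounded functions are dense by truncation, so there is a bounded $\varphi\in W^{1,H}(Q)\setminus V$.

Extend $a$ and $\varphi$ to $\Omega=(-3,3)^n$ by even reflections. Multiply $\varphi$ by a smooth cut-off equal to $1$ on $\overline Q$. Then $\varphi\in W^{1,H}_0(\Omega):=W^{1,H}(\Omega)\cap W_0^{1,p}(\Omega)$.

Let $F_j=D\varphi\,\mathbf 1_{\{|D\varphi|\le j\}}$, and let $u_j$ minimize
$$v\mapsto\int_\Omega\Big(\frac{|Dv|^p}p+\frac{a|Dv|^q}q-A(x,F_j)\cdot Dv\Big)$$
over $W_0^{1,H}(\Omega)$. Then $u_j$ solves the model equation with the bounded datum $F_j$, and every element of $W_0^{1,H}(\Omega)$ is an admissible test function. Testing with $u_j$ shows that $(u_j)$ is bounded in this space. Testing with $u_j-\varphi$ and using (2.1) gives
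$$\int\big(A(x,Du_j)-A(x,D\varphi)\big)\cdot D(u_j-\varphi)=-\int_{\{|D\varphi|>j\}}A(x,D\varphi)\cdot D(u_j-\varphi)\longrightarrow0.$$
By (2.2), $Du_j\to D\varphi$ in measure. Hence $u_j\rightharpoonup\varphi$ in $W^{1,H}(\Omega)$.

Suppose that $H(\cdot,Du_j)\in L^\gamma_{\rm loc}(\Omega)$ for every $j$. By Hölder's inequality and (C1), the mollifications satisfy
$$\|D(u_j)_\varepsilon\|_{L^\infty(Q)}=O(\varepsilon^{-n/(p\gamma)})=O(\varepsilon^{-\beta}).$$
Lemma 2.1(1) then gives $u_j|_Q\in V$. Since $V$ is weakly closed, $\varphi|_Q\in V$, a contradiction. Thus some $u_j$ violates $\mathrm{CZ}(\gamma)$.

### 6.3. Condition (C3)

Suppose that (C3) fails, and put $N=n-1$. Then $p<N$ and
$$\frac{N+\alpha}q<\frac Np-1.\tag{6.2}$$
Write $x=(x',t)$, denote balls of $\mathbb R^N$ by $B'$, and let $\Omega=B_1'\times(0,1)$. For $k\ge1$ set
$$y_k=2^{-k}e_1,\qquad r_k=2^{-k-3},\qquad M_k=k^{-2/p}r_k^{1-N/p}.$$
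The balls $B'_{2r_k}(y_k)$ are disjoint and lie in $B'_{3/4}$. Take $\zeta\in C_c^\infty(B_2')$ with $\zeta=1$ on $B_1'$, and define
$$a(x)=\operatorname{dist}\Big(x',\ \mathbb R^N\setminus\bigcup_kB'_{r_k}(y_k)\Big)^\alpha,\qquad\psi(x)=\sum_kM_k\,\zeta\Big(\frac{x'-y_k}{r_k}\Big).$$
Then $a\in C^{0,\alpha}$ and $aD\psi=0$. Also $\int_\Omega|D\psi|^p=C\sum k^{-2}<\infty$.

Let $u$ minimize $\int_\Omega(\frac1p|Dv|^p+\frac aq|Dv|^q)$ over $\psi+W_0^{1,p}(\Omega)$. It has finite energy and solves the model equation with $F=0$. It is also a local minimizer of $\mathcal P$ with coefficient $pa/q$.

Let $Z_k=B'_{r_k/2}(y_k)$. On $Z_k\times(0,1)$ we have $a\ge(r_k/2)^\alpha$ and $\psi=M_k$. Integrate $\partial_t(u-\psi)=\partial_tu$ from $t=0$ and use Hölder's inequality. For a.e. $t$,
$$\big(|u(\cdot,t)-M_k|\big)_{Z_k}\le\big(|Du|^q\big)_{Z_k\times(0,1)}^{1/q}\le Cr_k^{-(N+\alpha)/q}\Big(\int_\Omega a|Du|^q\Big)^{1/q}.$$
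By (6.2), the right-hand side is $o(M_k)$. So for all large $k$ and a.e. $t\in(0,1)$,
$$(u(\cdot,t))_{Z_k}\ge M_k/2.\tag{6.3}$$
Since $M_k\to\infty$, $u$ is not locally bounded.

Suppose that $Du\in L^s_{\rm loc}(\Omega)$ for some $s\in(p,N)$. For a.e. $t$ we would have $u(\cdot,t)\in W^{1,s}(B'_{3/4})\subset L^{Ns/(N-s)}(B'_{3/4})$. Therefore
$$(|u(\cdot,t)|)_{Z_k}\le C(t)\,r_k^{1-N/s}=o(M_k),$$
which contradicts (6.3). So $Du\notin L^s_{\rm loc}(\Omega)$ for any $s>p$, and $\mathrm{CZ}(\gamma)$ fails for every $\gamma>1$.

This completes the proofs of Theorem 1 and Corollary 3. ∎
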